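\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HHH}{\mathscr H}
\newcommand{\UUU}{\mathscr U}
\newcommand{\SSS}{\mathscr S}
\newcommand{\GGG}{\mathscr G}
\newcommand{\OOO}{\mathscr O}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\card}{\operatorname{Card}}
\newcommand{\SL}{\operatorname{SL}_2}
\newcommand{\SU}{\operatorname{SU}(2)}

\title{On the values of indefinite binary Hermitian forms on thin orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Ga$ be a convex cocompact subgroup of a Bianchi group, with critical exponent $\delta>3/2$. We give an asymptotic formula for the number of vectors of norm at most $T$ in a $\Ga$-orbit at which an irrational indefinite binary Hermitian form takes a value in a given interval. The error term has a power saving when the form is Diophantine. We also determine, with a polynomial rate in the discriminant, the critical exponents of the groups of automorphs in $\Ga$ of integral forms. The counting theorem can fail when $\delta<3/2$.
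\end{abstract}

\section{Introduction}

The values of an indefinite binary Hermitian form on an orbit of vectors are well understood when the acting group is a lattice. For an integral form and a finite index subgroup of a Bianchi group, Parkkonen and Paulin \cite{PP} count the representations of the integers of $[-s,s]$ modulo automorphs, and the answer is governed by the covolume of the group of automorphs. An irrational form is a real quadratic form of signature $(2,2)$. Its values at integer vectors are counted, under a Diophantine condition, by the quantitative Oppenheim theorem of Eskin, Margulis and Mozes \cite{EMM1,EMM2}. In this paper the lattice is replaced by a thin group. We prove a quantitative Oppenheim theorem for its orbits, and we find the size of its groups of automorphs.

The vectors of a thin orbit in a ball or a sector have been counted in \cite{KO,LO}. Our problem lies at a much finer scale. A form is bounded at a vector of norm $T$ when the direction of this vector is within $O(T^{-2})$ of the zero circle of the form. The count therefore depends on one prescribed slice of a fractal limit set. Marstrand's method \cite{Mar} describes almost every slice; see \cite{MO1} for limit sets and \cite{ARW} for projections in every direction. Shmerkin \cite{Shm} and Wu \cite{Wu} bound from above the dimension of every slice of certain self-similar sets. McMullen, Mohammadi and Oh \cite{MMO} show that orbits of circles under acylindrical groups are closed or dense, which is a qualitative analogue of the Oppenheim conjecture. We do not know of an earlier asymptotic formula for any explicit irrational form on a thin orbit.

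Let $\HHH$ be the real vector space of the forms
$$
f(x_1,x_2)=a|x_1|^2+2\operatorname{Re}(b\,x_1\overline{x_2})+c|x_2|^2,
$$
with discriminant $\Delta(f)=|b|^2-ac$ and norm $\|f\|=\max_{\|x\|=1}|f(x)|$. For $\xi=[x]\in\PP^1(\CC)$, put $f(\xi)=f(x)/\|x\|^2$. Fix a torsion-free convex cocompact subgroup $\Ga$ of $\SL(\CC)$ which preserves a lattice $L$ of $\HHH$, and whose critical exponent satisfies
$$
3/2<\delta<2 .
$$
Let $\Lambda$ be its limit set, and fix $v_0\in\CC^2-\{0\}$ with $[v_0]\notin\Lambda$. In the main example, $K$ is an imaginary quadratic field, $\Ga\subset\SL(\OOO_K)$, the lattice $L$ consists of the integral forms, and $v_0$ is any nonzero vector of $\OOO_K^2$.

A form is \emph{irrational} if it is not proportional to an element of $L$. It is \emph{Diophantine} if, for some $A>0$, we have $\|f-\lambda w\|\geq A^{-1}\|w\|^{-A}$ for all $w\in L-\{0\}$ and $\lambda\in\RR$. By Liouville's inequality, irrational forms with algebraic coordinates in a basis of $L$ are Diophantine. The group of automorphs of $f$ in $\Ga$ is denoted by $\Ga_f$, and its critical exponent by $\delta(\Ga_f)$.

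Let $\mu$ be the Patterson--Sullivan measure of $\Ga$ based at the point fixed by $\SU$, normalised by $\card\{v\in\Ga v_0:\|v\|\le T\}\sim\delta^{-1}\mu(\Lambda)T^{2\delta}$. For a bounded interval $I$ of length $|I|>0$, let
$$
N_f(I,T)=\card\{v\in\Ga v_0:\ \|v\|\le T,\ f(v)\in I\},\qquad
D_f(\eps)=\frac{\mu\{\xi:|f(\xi)|\le\eps\}}{2\eps}.
$$

\begin{theo}\label{main}
There exist $\eta>0$ and an open set $\UUU$ of indefinite forms, invariant under $\Ga$ and under nonzero scalars, with the following properties. The set $\UUU$ is a dense subset of the set of indefinite forms having a zero on $\Lambda$, and:
\begin{enumerate}
\item[(1)] If $f\in\UUU$ is irrational, then $D_f$ is slowly varying at $0$ and, as $T\to+\infty$,
$$
N_f(I,T)\sim\frac{|I|}{\delta-1}\;D_f(T^{-2})\;T^{2\delta-2}.
$$
\item[(2)] If $f\in\UUU$ is Diophantine, then $D_f$ has a limit $D_f(0)>0$ at $0$ and, for some $\eta_f>0$,
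$$
N_f(I,T)=\frac{|I|}{\delta-1}\;D_f(0)\;T^{2\delta-2}+O_{f,I}(T^{2\delta-2-\eta_f}).
$$
\item[(3)] If $f\in\UUU$ is a primitive element of $L$, then $\delta(\Ga_f)=\delta-1+O(\Delta(f)^{-\eta})$.
\item[(4)] Let $f\notin\UUU$ be indefinite. If $f$ is irrational, then $N_f(I,T)=O_{f,I}(T^{2\delta-2-\eta})$. If $f$ is primitive in $L$, then $\delta(\Ga_f)\le\delta-1-\eta$, apart from finitely many $\Ga$-orbits.
\end{enumerate}
\end{theo}

Assertion (1) needs no Diophantine condition, and it gives $N_f(I,T)=T^{2\delta-2+o(1)}$. For acylindrical groups, the condition $f\in\UUU$ can be replaced by a sign condition.

\begin{coro}\label{carpet}
Assume that $\Lambda$ is a Sierpi\'nski carpet. Then $\UUU$ contains every irrational form taking both signs on $\Lambda$. It also contains every primitive element of $L$ taking both signs on $\Lambda$, apart from finitely many $\Ga$-orbits.
\end{coro}

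Assertion (3) is the counterpart for thin groups of the covolume computations in \cite{PP}. Critical exponents of closed geodesic planes are studied in \cite{MO2,Sol} and in the recent preprint \cite{CE}. The latter obtains the limiting value $\delta-1$ and equidistribution results for convex cores with totally geodesic boundary. Our contribution on this point is the polynomial rate and the gap in (4). Examples, and the failure of Theorem \ref{main} below $3/2$, are discussed in the two final remarks. Groups with cusps are not treated.

The two main inputs are the multislicing theorem of B\'enard and He \cite{BH} and the equidistribution theorem of Lee and Oh \cite{LO}. The scheme of a closing lemma, a dimension bootstrap and an $L^2$ estimate comes from \cite{BG,LMW,BH}. Our height functions are modelled on those of \cite{EMM1,MO2}.

Two difficulties are specific to thin groups. First, the directions in which a plane can be followed inside the convex core depend on the plane, and their number is the very quantity to be computed. We run the bootstrap relative to an unknown maximal growth rate $h$, and only afterwards deduce that $h=\delta-1$. Second, the main term has no a priori lower bound. We control it by a difference inequality with delay.

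\section{Following a hyperbolic plane}

We write $fg=f\circ g$ and $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. The number $|g|=2\ln\|g\|$ is the distance by which $g$ moves the point of hyperbolic space fixed by $\SU$. We have $\|fg\|\le e^{|g|}\|f\|$, and $fa_t$ has coefficients $(e^ta,b,e^{-t}c)$. Let $\langle\cdot,\cdot\rangle$ be the polar form of $\Delta$, and put
$$
X=\{f:\Delta(f)=1\},\qquad X_R=\{f\in X:\|f\|\le R\}.
$$
Statements involving $R$ hold for all $R\ge1$. Implied constants and the word ``bounded'' may depend on $R$, but exponents never do.

We use three standard consequences of convex cocompactness (see \cite{Sul}).

\smallskip
(G1) Let $\ga=ua_{|\ga|}u'\in\Ga$ with $u,u'\in\SU$. For $0\le t\le|\ga|$ there is $\ga_t\in\Ga$, the \emph{ancestor} of $\ga$ at depth $t$, such that $\ga_t^{-1}ua_t$ lies in a fixed compact set. We take $\ga_0=\mathrm{id}$, and $\ga_t=\ga$ for $t\ge|\ga|$.

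\smallskip
(G2) We have $\card\{\ga:|\ga|\le t\}\ll e^{\delta t}$ and $\|\ga v_0\|^2\asymp e^{|\ga|}$. A ball of radius $r\le1$ centred on $\Lambda$ has $\mu$-measure $\asymp r^\delta$.

\smallskip
(G3) Let $\xi=[x]=u[1:0]$ with $u\in\SU$. Say that $\ga$ \emph{follows $\xi$ at depth $t$} if $\ga^{-1}ua_t$ is bounded, that is, if $|\ga|\le t+O(1)$ and $\|\ga^{-1}x\|^2\ll e^{-t}\|x\|^2$. In this case $\ga_s$ follows $\xi$ at depth $s$ for $s\le t$, and for bounded $f$, the form $f\ga$ is bounded if and only if $|f(\xi)|\ll e^{-t}$. Only $O(1)$ elements follow at depth $t$ some point of a given ball of radius $e^{-t}$. Every $\ga$ follows at depth $|\ga|$ all the points of some ball of radius $e^{-|\ga|}$ centred on $\Lambda$.

\smallskip
Let $f\in X$, and let $(a,b,c)$ be the coefficients of $fu$, with $u$ as in (G1). Then $|a|\le e^{-|\ga|}\|f\ga\|$, $|c|\le\|f\|$ and $|b|^2=1+ac$. Hence there is a constant $R_0$ such that
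\begin{equation}\label{convex}
\|f\ga_t\|\le\tfrac14R_0\big(1+e^{-t}\|f\|+e^{t-|\ga|}\|f\ga\|\big)\qquad(0\le t\le|\ga|).
\end{equation}
For $f\in X_R$ and $t\ge0$, let
$$
S_t(f)=S^R_t(f)=\{\ga\in\Ga:\ \big||\ga|-t\big|\le R,\ f\ga\in X_R\}.
$$
These are the orbit points at depth $t$ near the hyperbolic plane of $f$. We write $S_t^+(f)$ for $S_t^{R'}(f)$, where $R'$ depends only on $R$ and may change from line to line. By \eqref{convex},
\begin{equation}\label{factor}
\ga\in S_t(f),\ 0\le s\le t\quad\Longrightarrow\quad\ga_s\in S_s^+(f),\quad\ga_s^{-1}\ga\in S^+_{t-s}(f\ga_s).
\end{equation}

The form $f_0=2\operatorname{Im}(x_1\overline{x_2})$ has stabiliser $\SL(\RR)$, and $\SSS=f_0^\perp$ is the space of forms with real coefficients. For $f\in X_R$, choose a bounded $g_f\in\SL(\CC)$ with $f=f_0g_f$. If $\ga\in S_t(f)$, then $g_f\ga g_{f\ga}^{-1}\in\SL(\RR)$. Its Cartan decomposition gives an angle $\theta=\theta(\ga)$ with
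\begin{equation}\label{angle}
\ga=g_f^{-1}\,r_\theta\,a_t\,g,\qquad g\text{ bounded},
\end{equation}
where $r_\theta$ is the rotation by $\theta$. By (G3), for $s\le t$, the elements of $S_t(f)$ with angle in a given arc of length $e^{-s}$ have only $O(1)$ ancestors at depth $s$. In particular $\card S_t(f)\ll e^t$.

Fix $\beta$ with $\frac12<\beta<\delta-1$.

\begin{lemm}\label{contract}
For $f\in X_R$ and $w\in f^\perp-\{0\}$, we have $\sum_{\ga\in S_t(f)}\|w\ga\|^{-1/2}\ll e^{\beta t}\|w\|^{-1/2}$.
\end{lemm}

\begin{proof}
We may assume that $p=wg_f^{-1}\in\SSS$ has norm $1$. By \eqref{angle},
$$
\|w\ga\|\gg e^t\max\{|p(\cos\theta,\sin\theta)|,e^{-2t}\}.
$$
The set where $|p(\cos\theta,\sin\theta)|\le\lambda$ is covered by $O(1)$ arcs of length $\sqrt\lambda$. For $\lambda\ge e^{-2t}$, it therefore contains the angles of $O(e^t\sqrt\lambda)$ elements. Summing over dyadic $\lambda$ gives $O((1+t)e^{t/2})$.
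\end{proof}

We now measure the distance to rational forms. For $w,f\in X$, let $w_f=w-\langle w,f\rangle f\in f^\perp$. Then $(w\ga)_{f\ga}=w_f\ga$. Since $\langle w,f\rangle^2=1-\Delta(w_f)$, we have $\|w_f\|\asymp\min_\pm\|w\pm f\|$ for $f\in X_R$. For $Q\ge1$, let
$$
Y_Q=\Big\{\frac w{\sqrt{\Delta(w)}}:w\in L,\ 0<\Delta(w)\le Q\Big\},\qquad
V_Q(f)=\max\Big\{1,\sup_{w\in Y_Q}(Q\|w_f\|)^{-1/2}\Big\}.
$$
The set $Y_Q$ is $\Ga$-invariant. Two nonproportional elements of $Y_Q$ satisfy $\|w\wedge w'\|\gg1/Q$. So for $f\in X_R$, only $O(1)$ elements $w\in Y_Q$ have $Q\|w_f\|\ll1$, uniformly in $Q$. The function $V_Q$ is infinite on the closed discrete set $Y_Q$ and locally bounded elsewhere. Moreover
\begin{equation}\label{Vtrivial}
V_Q(f\ga)\le e^{|\ga|/2}V_Q(f),\qquad V_Q\le(Q'/Q)^{1/2}\,V_{Q'}\quad(Q\le Q').
\end{equation}

\begin{lemm}\label{excursion}
Uniformly in $Q\ge1$, $f\in X_R$ and $t\ge0$,
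$$
\sum_{\ga\in S_t(f)}V_Q(f\ga)\ll e^{\beta t}V_Q(f)+\sum_{j=0}^{\lfloor t\rfloor}e^{\beta(t-j)}\card S_j^+(f).
$$
\end{lemm}

\begin{proof}
The terms equal to $1$ are covered by $j=\lfloor t\rfloor$. Any other term equals $(Q\|w_f\ga\|)^{-1/2}$ for some $w\in Y_Q$ with $Q\|w_f\ga\|<1$. There are $O(1)$ elements $w$ with $Q\|w_f\|\le1$, and by Lemma \ref{contract} they contribute $O(e^{\beta t}V_Q(f))$.

Suppose that $Q\|w_f\|>1$. Consecutive ancestors differ by bounded elements, so $Q\|w_f\ga_j\|\asymp1$ for some integer $j\le t$. Given $j$ and $\ga_j\in S_j^+(f)$, there are $O(1)$ such $w$. By \eqref{factor} and Lemma \ref{contract} applied to $f\ga_j$, each contributes $O(e^{\beta(t-j)})$.
\end{proof}

Let $h$ be the infimum of the numbers $h'>\delta-1$ for which there is $Q$ such that, for every $R$,
$$
\card S_t(f)\ll e^{h't}\,V_Q(f)\qquad(f\in X_R,\ t\ge0).
$$
Then $\delta-1\le h\le1$. Put $q=(2-\delta)/(1-\beta)$, so that $0<q<1$.

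\begin{lemm}\label{apriori}
Let $h'>h$, and let $Q$ be large enough in terms of $h'$. For $f\in X_R$, $s,t\ge0$ and $E\subset S_t(f)$, with constants depending on $h'$ and $Q$,
\begin{gather}
\sum_{\ga\in S_t(f)}V_Q(f\ga)\ll e^{h't}V_Q(f),\qquad\card S_t(f)\ll e^{h't}V_Q(f)^q,\label{ap1}\\
\sum_{\ga\in E}\card S_s(f\ga)\ll e^{h's}(\card E)^{1-q}\big(e^{h't}V_Q(f)\big)^q.\label{ap2}
\end{gather}
\end{lemm}

\begin{proof}
The first bound follows from Lemma \ref{excursion} and the definition of $h$. For the second, we may assume that $h'\le1$. Define $m$ by $e^{(1-\beta)m}=V_Q(f)$, so that $e^{(1-h')m}\le V_Q(f)^q$. If $m\ge t$, the bound $\card S_t(f)\ll e^t$ suffices. If $m<t$, we use \eqref{factor}, and then Lemma \ref{excursion} with $\card S_j^+(f)\ll e^j$:
$$
\card S_t(f)\ll e^{h'(t-m)}\sum_{\ga\in S_m^+(f)}V_Q(f\ga)\ll e^{h'(t-m)}\big(e^{\beta m}V_Q(f)+e^m\big)=2e^{h't}e^{(1-h')m}.
$$
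Finally, \eqref{ap2} follows from \eqref{ap1} and H\"older's inequality.
\end{proof}

\section{Spreading the translates of a form}

We show that the forms $f\ga$, for $\ga\in S_t(f)$, nearly fill the three-dimensional space $X$.

Put $\kappa=(\delta-1-\beta)/2$. Call $f$ \emph{$(\eta,Q,k)$-generic} if $V_Q(f)+V_{e^{\kappa k}}(f)\le e^{\eta k}$. For $\alpha,\tau,\lambda>0$, let $P(\alpha,\tau,\lambda)$ be the following statement, in which $t=\tau k$ and $m=\lambda k$.
\begin{quote}
There are $\eta>0$ and $Q$ such that the following holds for every $R$, all large $k$ and every $(\eta,Q,k)$-generic $f\in X_R$. After removing at most $e^{ht-\eta k}$ elements from $S_t(f)$, each ball of radius $e^{-m}$ in $\HHH$ contains $f\ga$ for at most $e^{ht-\alpha m}$ of the remaining $\ga$.
\end{quote}
By \eqref{Vtrivial}, we may always replace $(\eta,Q)$ by $(\eta',Q')$ with $\eta'<\eta$ and $Q'\ge Q$.

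\begin{prop}\label{spread}
There is $\lambda_0\in\,]0,1[$ such that $P(3-\frac1{24},\tau,\lambda)$ holds for $1-\lambda_0\le\tau\le1$ and $0<\lambda\le\lambda_0$.
\end{prop}

The proof needs a closing lemma and a result from incidence geometry.

\begin{lemm}\label{closing}
Let $s$ be large, and let $f\in X_R$ satisfy $V_{e^{7s}}(f)\le e^{s/2}$. Then only $O(s)$ elements $g\in\Ga$ satisfy $|g|\le s$ and $\|fg-f\|\le e^{-11s}$.
\end{lemm}

\begin{proof}
Consider the linear map $w\mapsto(wg-w)_g$, indexed by these elements. In a basis of $L$, it has an integral matrix with entries $O(e^s)$. Let $r$ be its rank. Cramer's rule, applied to a nonzero $r\times r$ minor, shows that $f$ is within $O(e^{(r-12)s})$ of the kernel. This excludes $r=4$.

If $r=3$, the kernel is spanned by some $w\in L$ with $\|w\|\ll e^{3s}$. Then $0<\Delta(w)\le e^{7s}$, and $f$ is within $O(e^{-9s})$ of $\pm w/\sqrt{\Delta(w)}$. Hence $V_{e^{7s}}(f)\gg e^s$, a contradiction.

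So the kernel has dimension at least $2$. A nontrivial $g\in\Ga$ is loxodromic, and every form that it fixes vanishes at its two fixed points. The forms vanishing at two given points make up a plane of $\HHH$, which determines these points. All our elements therefore lie in one cyclic group. Translation lengths in $\Ga$ are bounded below, and the result follows.
\end{proof}

For $\rho=e^{-s}$, the set $\Pi_\theta=\{p\in\SSS:\|pr_\theta a_s\|\le\rho\}$ is comparable to a box with sides $1,\rho,\rho^2$.

\begin{theo}[B\'enard--He]\label{multi}
There is $\eps_1>0$, depending only on $\delta$, such that the following holds for small $\rho$ and $\frac1{100}\le\alpha\le3-\frac1{100}$. Let $\nu$ be a measure on a fixed ball of $\SSS$, and $\Xi$ a finitely supported probability measure on the circle. Assume that, for all $p$ and $\theta$,
$$
\nu(B(p,r))\le\rho^{-2\eps_1}r^\alpha\quad(\rho^2\le r\le1),\qquad
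\Xi(B(\theta,r))\le\rho^{-\eps_1}r^{\delta-3/2}\quad(\rho\le r\le1).
$$
Then there are $\theta$ in the support of $\Xi$ and $A\subset\SSS$ such that $\nu(\SSS-A)\le\rho^{\eps_1}$ and $\nu(A\cap(p+\Pi_\theta))\le\rho^{\alpha+\eps_1}$ for all $p$.
\end{theo}

This is the multislicing theorem for measures \cite[Sect.~2]{BH}, in dimension $3$, at scale $\rho^2$, for a family of rotations. Its hypothesis on the boxes is that, for all $r\ge\rho^2$, the long axis is $r$-close to a given plane, or the large face is $r$-close to a given line, with probability at most $\rho^{-\eps}$ times a fixed power of $r$. Here the long axis is spanned by $|x_2\cos\theta-x_1\sin\theta|^2$, and the large face is normal to $|x_1\cos\theta+x_2\sin\theta|^2$ for the Hilbert--Schmidt product. As in Lemma \ref{contract}, either event confines $\theta$ to $O(1)$ arcs of length $\sqrt r$. So the hypothesis follows from our assumption on $\Xi$.

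\begin{lemm}\label{relative}
If the assumption on $\nu$ holds with $\rho^{-\eps_1}$ in place of $\rho^{-2\eps_1}$, then one may require $\nu(\SSS-A)\le\rho^{\eps_1}\nu(\SSS)$ instead of $\nu(\SSS-A)\le\rho^{\eps_1}$.
\end{lemm}

\begin{proof}
We may assume that $0<\nu(\SSS)<1$. Let $\nu'$ be the sum of $N=\lceil1/\nu(\SSS)\rceil$ translates of $\nu$ by independent uniform vectors of the unit ball. The $\nu'$-mass of a dyadic cube of side $r\in[\rho^2,1]$ is a sum of independent variables of size $O(\rho^{-\eps_1}r^\alpha)$, with total mean $O(r^3)$. There are $O(\rho^{-6})$ relevant cubes. By Chernoff's bound, some choice of $\nu'$ satisfies the assumption of Theorem \ref{multi}. For the resulting set $A$, one of the $N$ translates gives mass at most $\rho^{\eps_1}/N$ to $\SSS-A$. Translate $A$ back.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spread}]
Let $\alpha_j=\frac1{100}+\frac{j\eps_1}4$. We prove $P(\alpha_j,\tau,\lambda)$ for $1-2^{-j-1}\le\tau\le1$ and $0<\lambda\le2^{-j}\kappa$ by induction on $j$, stopping when $\alpha_j\ge3-\frac1{24}$. At each step, the parameters $h'-h>0$, $1/Q$ and $\eta$ are chosen last, in this order, and small enough.

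\medskip\noindent\emph{The case $j=0$.}
Put $s=m/13$, and remove the $\ga\in S_t(f)$ with $V_{e^{7s}}(f\ga)>e^{s/2}$. By \eqref{Vtrivial}, $V_{e^{7s}}(f)\le e^{\kappa k/2+\eta k}$. Since $(h'-\beta)t\ge\kappa k$, Lemma \ref{excursion} and \eqref{ap1} show that $O(e^{h't+\eta k-s/2})$ elements are removed, which is acceptable.

Let $B$ be a ball of radius $e^{-13s}$ containing a remaining form $f'$. Suppose that $\ga,\tilde\ga\in S_t(f)$ have the same ancestor at depth $t-s/3$, and that $f\ga,f\tilde\ga\in B$. Then $g=\tilde\ga^{-1}\ga$ satisfies $|g|\le s$ and $\|f'g-f'\|\le e^{-11s}$. By Lemma \ref{closing}, each ancestor accounts for $O(s)$ elements. So the number of $\ga$ with $f\ga\in B$ is
$$
O\big(s\,e^{h'(t-s/3)+\eta k}\big)\le e^{ht-s/7}\le e^{ht-m/100}.
$$

\medskip\noindent\emph{The inductive step.}
Let $\alpha=\alpha_j$, and let $(\tau,\lambda)$ be in the range for $j+1$. Put $s=m/2$ and $\rho=e^{-s}$. Fix $\eps>0$, small in terms of $\eps_1\lambda$. We write $A\lesssim B$ if $A\le e^{C\eps k}B$ for large $k$, with $C$ an absolute constant.

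Apply the induction hypothesis at depth $t-s$, with a finite $\eps$-dense set of scale parameters in $[\lambda/2,3\lambda/2]$. Together with \eqref{ap1}, this gives $\GGG\subset S^+_{t-s}(f)$ such that:
\begin{itemize}
\item $V_Q(f\sigma)\le e^{\eps k}$ for all $\sigma\in\GGG$;
\item a ball of radius $r\in[\rho^3,\rho]$ contains $f\sigma$ for $\lesssim e^{h(t-s)}r^\alpha$ elements $\sigma\in\GGG$;
\item the complement of $\GGG$ has at most $e^{h(t-s)-\eta_1k}$ elements, where $\eta_1>0$ does not depend on $h',Q,\eta$.
\end{itemize}
Write each $\ga\in S_t(f)$ as $\sigma\ga'$ with $\sigma=\ga_{t-s}$. Remove $\ga$ if $\sigma\notin\GGG$ or if $V_Q(f\ga)>e^{\eps k}$. By \eqref{ap2} and \eqref{ap1}, the number removed is $O\big(e^{h't+\eta k}(e^{-(1-q)\eta_1k}+e^{-\eps k})\big)$, which is acceptable.

Partition $\HHH$ into cubes $Z$ of side $\rho$, and let $\GGG_Z=\{\sigma\in\GGG:f\sigma\in Z\}$. If $\GGG_Z$ is nonempty, let $f_Z$ be one of the corresponding forms $f\sigma$. The key point is that the possible continuations $\ga'$ of all the $\sigma\in\GGG_Z$ lie in the single set $\Sigma_Z=S_s^+(f_Z)$. Define their angles by \eqref{angle} for $f_Z$. For $0\le i\le s$, the elements of $\Sigma_Z$ with angle in an arc of length $e^{-i}$ have $O(1)$ ancestors at depth $i$. By \eqref{Vtrivial} and \eqref{ap1}, their number is
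\begin{equation}\label{arcs}
O\big(e^{h'(s-i)+i/2}\,V_Q(f_Z)\big)\lesssim e^{hs}e^{-(\delta-3/2)i}.
\end{equation}

For $\sigma\in\GGG_Z$, we have $\langle f\sigma,f_Z\rangle=1-\frac12\Delta(f\sigma-f_Z)=1+O(\rho^2)$. Set
$$
p_\sigma=\rho^{-1}\Big(\frac{f\sigma}{\langle f\sigma,f_Z\rangle}-f_Z\Big)g_{f_Z}^{-1}\in\SSS .
$$
These points are bounded, and $\|p_\sigma-p_{\tilde\sigma}\|\asymp\rho^{-1}\|f\sigma-f\tilde\sigma\|$. Let $\nu$ give mass $\rho^{-\alpha}e^{-h(t-s)}$ to $p_\sigma$ for each $\sigma\in\GGG_Z$. Then $\nu(B(p,r))\lesssim r^\alpha$ for $\rho^2\le r\le1$. If $\ga'\in\Sigma_Z$ and $\|f\sigma\ga'-f\tilde\sigma\ga'\|\le2\rho^2$, then $\|(p_\sigma-p_{\tilde\sigma})g_{f_Z}\ga'\|\ll\rho$, because both forms are bounded. By \eqref{angle}, the $p_\sigma$ for which $f\sigma\ga'$ lies in a given ball of radius $\rho^2$ are therefore covered by $O(1)$ translates of $\Pi_{\theta(\ga')}$.

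Call $\ga'\in\Sigma_Z$ \emph{good} if there is a set $A=A_{Z,\ga'}$ as in Lemma \ref{relative} for $\nu$ and the angle $\theta(\ga')$. At most $e^{hs-\eps k}$ elements of $\Sigma_Z$ are not good. Otherwise, by \eqref{arcs}, the distribution $\Xi$ of their angles would satisfy the assumption of Theorem \ref{multi}, and one of them would be good.

Remove $\sigma\ga'$, where $\sigma\in\GGG_Z$, if $\ga'$ is not good or if $p_\sigma\notin A_{Z,\ga'}$. Since $\card\GGG\ll e^{h'(t-s)+\eta k}$, the first condition removes $O(e^{h't+\eta k-\eps k})$ elements, and the second removes $\lesssim e^{ht}\rho^{\eps_1}$. Both are acceptable.

Let $B$ be a ball of radius $\rho^2=e^{-m}$ containing a remaining form $f'$. If $f\sigma\ga'\in B$, then $\|f'\ga'^{-1}-f\sigma\|\ll\rho$. Hence $\ga'^{-1}\in S_s^+(f')$, which leaves $\lesssim e^{hs}$ choices for $\ga'$. For each of them there are $O(1)$ choices for $Z$, and then $O(e^{h(t-s)}\rho^{2\alpha+\eps_1})$ choices for $\sigma$. The total is $\lesssim e^{ht-(\alpha+\eps_1/2)m}$. For $\eps$ small, this proves $P(\alpha_{j+1},\tau,\lambda)$.
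\end{proof}

\section{Counting vectors near a circle}

For $n\ge0$, let $\mu_n$ be the measure on $\CC^2$ giving mass $e^{-\delta n}$ to each point of $e^{-n/2}\Ga v_0$. A \emph{weight} is a smooth function $W$ on $\CC^2$, invariant under scalars of modulus one, supported in the annulus $\{1/R\le\|x\|\le R\}$, and with $\|W\|_{C^5}\le R$. Put
$$
\mu_\infty(W)=\int\!\!\int_0^\infty W(\sqrt y\,x_\xi)\,y^{\delta-1}\,dy\,d\mu(\xi),
$$
where $x_\xi$ is a unit vector in the line $\xi$. By Lee and Oh \cite[Theo.~1.6]{LO}, there is $\eta_0>0$ such that, for all weights,
\begin{equation}\label{leeoh}
\mu_n(W)=\mu_\infty(W)+O(e^{-\eta_0n}).
\end{equation}
Their theorem is stated for integrals over expanding closed horospheres, with an error controlled by five derivatives. To obtain \eqref{leeoh}, let $n_z=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$, write $v_0=g_0(1,0)$, and use the Iwasawa decomposition to write $W(g(1,0))=\int_\CC\psi(gn_z)\,dz$. The horospherical integral $\int_\CC\sum_\ga\psi(\ga g_0n_za_{-n})\,dz$ then equals $e^{(\delta-2)n}\mu_n(W)$.

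Let $\varphi$ be a real function supported in $[-R,R]$ with $\|\varphi\|_{C^1}\le R$. For $0\le k\le n\le\infty$, with $k$ finite, define
$$
J_{n,k}(f;W,\varphi)=\int W(x)\,e^k\varphi(e^kf(x))\,d\mu_n(x).
$$
The case $k=n$ is our smoothed counting function:
\begin{equation}\label{count}
\sum_{v\in\Ga v_0}W(e^{-n/2}v)\,\varphi(f(v))=e^{(\delta-1)n}J_{n,n}(f;W,\varphi).
\end{equation}

\begin{lemm}\label{decomp}
For $f\in X_R$ and $0\le t\le k\le n$, we have
$$
J_{n,k}(f;W,\varphi)=e^{-(\delta-1)t}\sum_{\ga\in S_t^+(f)}J_{n-t,k-t}(f\ga;W_\ga,\varphi),
$$
where the $W_\ga$ are weights, for a larger value of $R$, which do not depend on $n$. In particular,
\begin{equation}\label{trivial}
|J_{n,k}(f;W,\varphi)|\ll e^{-(\delta-1)k}\card S_k^+(f).
\end{equation}
\end{lemm}

\begin{proof}
We may assume that $n$ is finite, and then pass to the limit. Let $C$ be large, and let $\chi\ge0$ be smooth, compactly supported and equal to $1$ on $[0,C]$. For $|\ga|\le t+C$, put $\psi_\ga(x)=\chi(e^t\|\ga^{-1}x\|^2/\|x\|^2)$. If $x=e^{-n/2}\sigma v_0$ is in the support of $W$, then $|\sigma|=n+O(1)$ and $\psi_{\sigma_t}(x)=1$. Let $\iota$ be a smooth function with $\iota(y)=1/y$ for $y\ge1$, and put
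$$
W_\ga(x')=\Big(W\,\psi_\ga\;\iota\big(\textstyle\sum_{\ga'}\psi_{\ga'}\big)\Big)(e^{-t/2}\ga x').
$$
The matrix $e^{-t/2}\ga$ is bounded. By (G3), $\ga'^{-1}\ga$ is bounded whenever the supports of $\psi_\ga$ and $\psi_{\ga'}$ meet. So $W_\ga$ is a weight.

The substitution $x=e^{-t/2}\ga x'$ turns $\mu_n$ into $e^{-\delta t}\mu_{n-t}$ and $f(x)$ into $e^{-t}(f\ga)(x')$. This gives the formula. By (G3), only the $\ga\in S_t^+(f)$ contribute. Taking $t=k$ gives \eqref{trivial}.
\end{proof}

Identify $\PP^1(\CC)$ with the unit sphere of $\RR^3$. Every $f\in X$ can be written
$$
f(\xi)=\ell(p)\,(p+\omega\cdot\xi),\qquad\ell(p)=(1-p^2)^{-1/2},
$$
with $|p|<1$ and $\omega$ a unit vector. We give $X$ the measure $df=dp\,d\omega$. The next lemma is a form of Marstrand's energy estimate.

\begin{lemm}\label{energy}
Assume that $\int\varphi=0$ and $n\ge m\ge0$. Let $F(f)=\sup_W|J_{n,m}(f;W,\varphi)|$, the supremum being over all weights. Then $\int_{X_R}F^2\,df\ll e^{-(\delta-1)m}$.
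\end{lemm}

\begin{proof}
Let $\zeta(p)\ge0$ be smooth, compactly supported in $]-1,1[$, and equal to $1$ on $X_R$. Let $x,x'$ be in the annulus, with directions $\xi,\xi'$ at Euclidean distance $r$. We claim that
$$
\int\zeta(p)\,e^{2m}\varphi(e^mf(x))\,\varphi(e^mf(x'))\,df=O\big(\min\{e^m,e^{-m}r^{-2}\}\big).
$$
The first bound follows by integrating in $p$. For the second, we may assume that $re^m$ is large. Write $\omega=z(\xi'-\xi)/r+\sqrt{1-z^2}\,\omega'$, with $\omega'$ in the unit circle orthogonal to $\xi'-\xi$, and put $y=p+\omega\cdot\xi$. Then $df=dy\,dz\,d\omega'$, and
$$
f(x)=\|x\|^2\ell(p)\,y,\qquad f(x')=\|x'\|^2\ell(p)\,(y+rz).
$$
The integrand vanishes unless $|y|,r|z|\ll e^{-m}$. This region has measure $O(e^{-2m}/r)$, and on it $p=-\omega'\cdot\xi+O(e^{-m}/r)$. Replacing $p$ by $-\omega'\cdot\xi$ in $\zeta$ and $\ell$ changes the integral by $O(e^{-m}r^{-2})$. After this replacement, the integral in $z$ is zero. This proves the claim.

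By (G2) and (G3), for $i\le n$, the points of the annulus with direction in a ball of radius $e^{-i}$ have $\mu_n$-measure $O(e^{-\delta i})$. So for any function $W$ on the annulus with $|W|\le1$,
$$
\int_{X_R}|J_{n,m}(f;W,\varphi)|^2\,df\ll\sum_{0\le i\le m}e^{2i-m}e^{-\delta i}\ll e^{-(\delta-1)m}.
$$
The Fourier coefficients of a weight, on a cube of $\RR^4$ containing the annulus, are $O((1+|l|)^{-5})$ for $l\in\ZZ^4$. Apply the last bound to each Fourier mode, and conclude by Minkowski's inequality.
\end{proof}

Proposition \ref{spread} turns this mean estimate into a pointwise one.

\begin{prop}\label{cancel}
There are $\eta>0$ and $Q_0$ with the following property. Put $U_k=V_{Q_0}+V_{e^{\kappa k}}$. If $\int\varphi=0$, then for all $f\in X_R$ and $0\le k\le n$,
$$
|J_{n,k}(f;W,\varphi)|\ll e^{(h-\delta+1-\eta)k}\,U_k(f).
$$
\end{prop}

\begin{proof}
We may assume that $k$ is large. Let $m=\lambda_0k/3$ and $t=k-m$. By Lemma \ref{decomp},
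$$
|J_{n,k}(f;W,\varphi)|\le e^{-(\delta-1)t}\sum_{\ga\in S_t^+(f)}F(f\ga),
$$
where $F$ is as in Lemma \ref{energy}, with $n-t$ in place of $n$.

Assume first that $f$ is $(\eta_2,Q,k)$-generic, with $\eta_2$ small and $Q$ large. By Proposition \ref{spread}, outside a set $E$ of at most $e^{ht-\eta_1k}$ elements, each ball of radius $e^{-3m}$ contains at most $e^{ht+m/8}e^{-9m}$ of the forms $f\ga$. Here $\eta_1>0$ is fixed before $\eta_2$ and $Q$. The function $F$ is $O(e^{2m})$-Lipschitz, and its integral over bounded sets is $O(e^{-m/4})$ by Lemma \ref{energy}. Hence
$$
\sum_{\ga\notin E}F(f\ga)\ll e^{ht+m/8}\big(e^{-m/4}+e^{-m}\big)\ll e^{ht-m/8}.
$$
By \eqref{trivial} and \eqref{ap2},
$$
\sum_{\ga\in E}F(f\ga)\ll e^{-(\delta-1)m}\,e^{h'k+\eta_2k-(1-q)\eta_1k}.
$$
Choosing $h'-h$, $1/Q$ and $\eta_2$ small gives the result for generic $f$.

Now choose $h''$ with $0<h''-h\le(1-q)\eta_2/4$, and choose $Q_0\ge Q$ such that \eqref{ap1} holds for $h''$ and $Q_0$. If $U_k(f)\le e^{\eta_2k/2}$, then $f$ is $(\eta_2,Q,k)$-generic. Otherwise, \eqref{trivial} and \eqref{ap1} give
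$$
|J_{n,k}(f;W,\varphi)|\ll e^{(h''-\delta+1)k}U_k(f)^q\le e^{(h-\delta+1)k-(1-q)\eta_2k/4}\,U_k(f),
$$
as required.
\end{proof}

\section{Distributing the values of a form}

We now prove Theorem \ref{main}. Since $N_{\lambda f}(\lambda I,T)=N_f(I,T)$ and $D_{\lambda f}(\lambda\eps)=D_f(\eps)/\lambda$ for $\lambda>0$, it suffices to construct $\UUU\cap X$ and to treat forms in $X$.

Fix smooth compactly supported functions $\chi_0\ge0$ on $]0,\infty[$ and $\varphi_0\ge0$ on $\RR$, with $\int\chi_0(y)y^{\delta-2}dy=\int\varphi_0=1$ and $\varphi_0(0)>0$. Put $W_0(x)=\chi_0(\|x\|^2)$ and $c_0=\frac18\min\{\eta,\eta_0,\delta-1-\beta\}$, with $\eta$ from Proposition \ref{cancel}. For $f\in X_R$ and integers $j\ge0$, let
$$
d_j=J_{\infty,j}(f;W_0,\varphi_0),\qquad M_0=\max\{1,d_0\},\qquad M_{j+1}=\max\{d_{j+1},e^{-c_0}M_j\}.
$$
Then $M_j\ge e^{-c_0j}$, and $M_i\le e^{c_0(j-i)}M_j$ for $i\le j$. We have
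\begin{equation}\label{compare}
\card S_j(f)\ll e^{(\delta-1)j}M_j,\qquad e^{(\delta-1)j}d_j\ll\card S_j^+(f).
\end{equation}
The second bound is \eqref{trivial}. For the first, (G3) attaches to each $\ga\in S_j(f)$ a ball of measure $\gg e^{-\delta j}$ on which $|f|\ll e^{-j}$. These balls have bounded overlap. So $\card S_j(f)\ll e^{(\delta-1)j}d_{j-C}$ for some constant $C$ and all $j\ge C$.

Let $\int\varphi=0$, and let $k\le j\le n$ with $j,k$ integers. Apply Lemma \ref{decomp} with $t=j-k$, then Proposition \ref{cancel} to each term, and finally Lemma \ref{excursion} and \eqref{compare}. This gives
\begin{equation}\label{delay}
|J_{n,j}(f;W,\varphi)|\le C_R\,e^{(h-\delta+1-\eta)k}\big(M_{j-k}+e^{-2c_0(j-k)}U_k(f)\big).
\end{equation}
In particular, the right side bounds $|d_{j+1}-d_j|$, which is the case $\varphi(y)=e\,\varphi_0(ey)-\varphi_0(y)$.

\begin{lemm}
We have $h=\delta-1$.
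\end{lemm}

\begin{proof}
Suppose not, and choose $\lambda>0$ with $h-\delta+1-\eta/2\le\lambda<h-\delta+1$. Fix $k$ such that $1+2C_{R_0}e^{-\eta k/2}\le e^\lambda$. For $f\in X_{R_0}$, the bound $M_j\le Ce^{\lambda j}U_k(f)$ holds for $j\le k$, with some $C\ge1$ independent of $f$. If it holds up to $j\ge k$, then \eqref{delay} gives
$$
d_{j+1}\le Ce^{\lambda j}U_k(f)\big(1+2C_{R_0}e^{-\eta k/2}\big),
$$
so it holds for $j+1$. By \eqref{compare}, for every $R$ and every $f\in X_{R_0}$,
$$
\card S_t^R(f)\ll e^{(\delta-1+\lambda)t}\,V_Q(f),\qquad Q=\max\{Q_0,e^{\kappa k}\}.
$$
If $f\in X_R$, $t$ is large and $\ga\in S_t(f)$, then $f\ga_{\ln R}\in X_{R_0}$ by \eqref{convex}. By \eqref{factor} and \eqref{Vtrivial}, the bound extends to all $f\in X_R$. This contradicts the definition of $h$.
\end{proof}

Call $j\ge k$ \emph{late} for $(f,k)$ if $U_k(f)\le e^{c_0(j-k)}$. For late $j$ and $\int\varphi=0$, inequality \eqref{delay} becomes
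\begin{equation}\label{late}
|J_{n,j}(f;W,\varphi)|\le2C_R\,e^{-\eta k/2}M_j.
\end{equation}

\medskip\noindent\textbf{The set $\UUU$.}
Choose an integer $k(R)\ge1$ with $2C_Re^{-\eta k(R)/2}\le1-e^{-c_0/2}$. Let $f\in X_R$ and $k\ge k(R)$, and assume that $U_k(f)<\infty$. Call $j$ a \emph{record} if $d_j>e^{-c_0}M_{j-1}$, in which case $M_j=d_j$. If a late $j$ is a record, then $d_{j+1}\ge e^{-c_0/2}d_j$ by \eqref{late}, so $j+1$ is a record too. There are thus two cases:
\begin{itemize}
\item[(A)] all large $j$ are records, and satisfy $|d_{j+1}/d_j-1|\le2C_Re^{-\eta k/2}$;
\item[(B)] no late $j$ is a record, and $M_j=O_f(e^{-c_0j})$.
\end{itemize}
Consider the $\Ga$-invariant quantity
$$
\mathfrak e(f)=\sup_R\,\limsup_{t\to\infty}\frac1t\ln\big(1+\card S_t^R(f)\big).
$$
By \eqref{compare}, $\mathfrak e(f)\le\delta-1-c_0$ in case (B). In case (A),
\begin{equation}\label{exponent}
\mathfrak e(f)\ge\delta-1-c_0/2,\qquad|\mathfrak e(f)-\delta+1|\ll e^{-\eta k/2}.
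\end{equation}
Put $Q_1=\max\{Q_0,e^{\kappa k(R_0)}\}$ and
$$
\UUU\cap X=\{f\in X-Y_{Q_1}:\ \mathfrak e(f)>\delta-1-c_0\}.
$$
By \eqref{convex}, every $f$ with $\mathfrak e(f)>0$ has a $\Ga$-translate of norm less than $R_0$. A form in $X_{R_0}-Y_{Q_1}$ belongs to $\UUU$ if and only if it is in case (A) for $k=k(R_0)$. Being a record at a given $j$ is an open condition on $f$, and $U_k$ is locally bounded outside $Y_{Q_1}$. So $\UUU$ is open. In case (A) we have $d_j>0$ for large $j$, so every element of $\UUU$ has a zero on $\Lambda$.

Conversely, let $O\subset X$ be a bounded neighbourhood of a form vanishing at $\xi_1\in\Lambda$. Integrating first in $p$, and using that $\mu$ charges every neighbourhood of $\xi_1$, we get $\liminf_j\int_Od_j\,df>0$. By Lemma \ref{energy}, the series $\sum_j\|d_{j+1}-d_j\|_{L^2(O)}$ converges. So $d_j$ has a positive limit on a subset of $O$ of positive measure, and there $\mathfrak e(f)\ge\delta-1$. Hence $O$ meets $\UUU$.

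\medskip\noindent\textbf{Proof of (3) and (4).}
Let $w\in L$ be primitive and indefinite, and put $f=w/\sqrt{\Delta(w)}$. The set $f\Ga\cap X_R$ is finite, so $\{\ga:f\ga\in X_R\}$ is a finite union of cosets of $\Ga_f$. Hence $\mathfrak e(f)=\delta(\Ga_f)$. Also, $f\notin Y_Q$ if and only if $Q<\Delta(w)$.

If $f\in\UUU$, translate it into $X_{R_0}$, and let $k$ be the largest integer with $e^{\kappa k}<\Delta(w)$. Then $k\ge k(R_0)$, $U_k(f)<\infty$, and case (A) holds. So \eqref{exponent} gives (3).

If $f\notin\UUU$ and $\mathfrak e(f)>\delta-1-c_0$, then $f\Ga$ meets the finite set $Y_{Q_1}\cap X_{R_0}$. For an irrational form outside $\UUU$, we have $\mathfrak e\le\delta-1-c_0$, and \eqref{count} and \eqref{trivial} bound its counting function by $O(T^{2\delta-2-c_0})$. This proves (4).

\medskip\noindent\textbf{Proof of (1) and (2).}
Let $f\in\UUU\cap X_R$ be irrational, and let $W(x)=\chi(\|x\|^2)$ be a weight. Let $j=\lfloor n\rfloor$, and assume that $j-k$ is late for $(f,k)$. We claim that, for $n'\in\{n,\infty\}$,
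\begin{equation}\label{final}
J_{n',n}(f;W,\varphi)=d_j\int\varphi\;\int\chi(y)y^{\delta-2}dy+O(e^{-c_0k}M_j).
\end{equation}

The difference $J_{n',n}(f;W,\varphi)-(\int\varphi)J_{n',j-k}(f;W,\varphi_0)$ telescopes into $k+1$ terms of the form $J_{n',i}(f;W,\varphi')$, with $j-k\le i\le j$ and $\int\varphi'=0$. By \eqref{late}, each is $O(e^{-3c_0k}M_j)$. Lemma \ref{decomp} with $t=j-k$, together with \eqref{leeoh} and \eqref{compare}, gives
$$
J_{n,j-k}(f;W,\varphi_0)-J_{\infty,j-k}(f;W,\varphi_0)=O(e^{-\eta_0k}M_{j-k}).
$$
Telescoping back to $j$, we get $J_{n',n}(f;W,\varphi)=(\int\varphi)J_{\infty,j}(f;W,\varphi_0)+O(e^{-c_0k}M_j)$.

To change the weight, put $(\chi*\varphi)(z)=\int\chi(y)\varphi(yz)y^{\delta-1}dy$. Its integral is $\int\varphi\int\chi(y)y^{\delta-2}dy$, and
\begin{equation}\label{radial}
J_{\infty,n}(f;W,\varphi)=\int e^n\,(\chi*\varphi)(e^nf(\xi))\,d\mu(\xi).
\end{equation}
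Since $\chi*(\chi_0*\varphi_0)=\chi_0*(\chi*\varphi_0)$, we have $J_{\infty,j}(f;W,\chi_0*\varphi_0)=J_{\infty,j}(f;W_0,\chi*\varphi_0)$. By \eqref{late}, up to $O(e^{-c_0k}M_j)$, the left side is $J_{\infty,j}(f;W,\varphi_0)$ and the right side is $d_j\int\chi(y)y^{\delta-2}dy$. This proves \eqref{final}.

Since $f$ is irrational and lies in $\UUU$, case (A) holds for every $k\ge k(R)$. Hence $M_j=d_j$ for large $j$, the ratio $d_{j+1}/d_j$ tends to $1$, and the error in \eqref{final} is $o(d_j)$. Approximating indicator functions from above and below in \eqref{count} gives
\begin{equation}\label{shell}
\card\{v\in\Ga v_0:\ e^{n-1}<\|v\|^2\le e^n,\ f(v)\in I\}\sim|I|\;\frac{1-e^{1-\delta}}{\delta-1}\;d_{\lfloor n\rfloor}\,e^{(\delta-1)n}.
\end{equation}
In \eqref{radial}, take $\chi\ge0$ supported near $1$, and let $\varphi$ approximate the indicator function of $[-1,1]$ from above and below. This gives $D_f(e^{-n})\sim d_{\lfloor n\rfloor}$, so $D_f$ is slowly varying. Summing \eqref{shell} over $n=2\ln T,\ 2\ln T-1,\dots$, and using $d_{j+1}/d_j\to1$, proves (1).

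Assume finally that $f$ is Diophantine. An element of $Y_Q$ near $\pm f$ comes from a vector of $L$ of norm $O(\sqrt Q)$. So $U_k(f)\le e^{A'k}$ for some $A'$ and all large $k$. We may therefore take $k=\lfloor\lambda j\rfloor$ for a small $\lambda=\lambda(f)>0$. Then \eqref{late} gives $d_{j+1}/d_j=1+O(e^{-c_0\lambda j})$, so $d_j$ converges exponentially fast to a positive limit, which is $D_f(0)$.

By linearity, the error in \eqref{final} is now $O_f(e^{-c_0\lambda n}\|\chi\|_{C^5}\|\varphi\|_{C^1})$ for functions with fixed supports. Smoothing the indicator functions at scale $e^{-c_0\lambda n/7}$ gives \eqref{shell} with an exponentially small relative error. Summing over the shells proves (2), and completes the proof of Theorem \ref{main}.\hfill$\Box$

\begin{proof}[Proof of Corollary \ref{carpet}]
The forms of $X$ taking both signs on $\Lambda$ make up an open set $X^*$, the space of oriented circles separating $\Lambda$. We use three results of \cite[Theo.~1.4 and Sect.~2]{MMO}. Every $\Ga$-orbit in $X^*$ is closed or dense in $X^*$. A closed orbit has a nonelementary stabiliser. A union of infinitely many closed orbits is dense.

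The set $\UUU\cap X^*$ is open, invariant and nonempty. So $X^*-\UUU$ is a finite union of closed orbits. As in the proof of Lemma \ref{closing}, the forms fixed by a nonelementary subgroup of $\Ga$ make up a rational subspace of dimension at most one. These orbits therefore contain no irrational form.
\end{proof}

\medskip\noindent\textbf{Remark 1.}
The hypothesis $\delta>3/2$ cannot be dropped. Let $f_1$ be an indefinite integral form which is anisotropic over $K$. Let $\Ga\subset\SL(\OOO_K)$ be convex cocompact, and assume that it contains a finite index subgroup $\Ga_1$ of the group of automorphs of $f_1$. Then $\Ga_1$ is a cocompact Fuchsian group.

Let $l$ be a nonzero linear form with algebraic coefficients whose kernel is a zero of $f_1$, and put $f=f_1+|l|^2$. The only degenerate line in the pencil spanned by $f$ and $f_1$ is $\RR|l|^2$. This line is irrational because $f_1$ is anisotropic. So $f$ is irrational and algebraic, hence Diophantine.

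There are $\gg T$ vectors $v\in\Ga_1v_0$ with $\|v\|\le T$ and $|l(v)|\le1$. They come from the orbit points at depth $2\ln T-O(1)$ over an arc of length $\asymp1/T$. All of them satisfy $f(v)\in I=f_1(v_0)+[0,1]$, so $N_f(I,T)\gg T$. If $\delta<3/2$, this is incompatible with both (2) and (4). Such groups exist: take the free product of $\Ga_1$ with a high power of a loxodromic element having both fixed points close together off the circle of $f_1$. Its critical exponent is close to $1$.

\medskip\noindent\textbf{Remark 2.}
By Bowen's theorem \cite{Bow}, every Bianchi group contains free convex cocompact subgroups with $\delta$ arbitrarily close to $2$, and Theorem \ref{main} applies to them. For Corollary \ref{carpet}, start from a closed hyperbolic manifold defined by an anisotropic integral quadratic form of signature $(3,1)$, and containing a nonseparating embedded totally geodesic surface \cite{Mil}. Cut the associated $N$-fold cyclic cover along one lift of this surface. The resulting group preserves a lattice of $\HHH$, and its limit set is a carpet. The volume of the convex core tends to infinity with $N$ while its boundary stays fixed, so $\delta$ tends to $2$.

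\end{document}
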